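# Critical percolation on finite transitive graphs and the universality of the Interacting Multiplicative Coalescent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bond percolation on any sequence of finite vertex-transitive graphs whose random walk triangle diagram is small, and show that the spectrum of the walk determines the type of critical scaling limit. If the relaxation time is $o(n^{1/3})$, the component sizes converge to Aldous' standard multiplicative coalescent. If exactly $m$ eigenvalues lie within $O(n^{-1/3})$ of $1$, the graph has $m$ hidden classes, and the limit points are interacting multiplicative coalescents. The proof combines a derivation of Aldous' limit from the triangle condition with an infrared bound that needs no Fourier transform.

## 1 Introduction

Aldous [2] proved that the component sizes of the near-critical Erdős–Rényi graph converge to the *standard multiplicative coalescent* $(\mathbf X^*(\lambda),\lambda\in\mathbb R)$. This Markov process lives in the space $l^2_\searrow$ of non-increasing, non-negative, square-summable sequences. Any two of its blocks, of masses $x$ and $y$, coalesce at rate $xy$.

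Konarovskyi and Limic [15] found another limit in the stochastic block model with $m$ critical classes and inter-class edge probabilities of order $n^{-4/3}$. They named it the *interacting multiplicative coalescent*, and suggested that it should occur in other networks. We prove that both limits are universal among transitive graphs of high effective dimension.

A *transitive network* is a set $V$ of $n$ vertices with a symmetric stochastic matrix $J$ that has zero diagonal and is invariant under a transitive permutation group $\Gamma$. Each pair $\{v,w\}$ carries an independent Poisson process of rate $J(v,w)$, and is open from its first arrival onwards. If $J$ is the simple random walk on a transitive graph of degree $\Delta$, then at time $t$ we see percolation with parameter $1-e^{-t/\Delta}$.

Let $1=\mu_1\ge\mu_2\ge\dots$ be the eigenvalues of $J$. We consider sequences of networks with $n\to\infty$ such that, for a fixed $m\ge1$ and a small absolute constant $\beta_0$,
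$$n^{1/3}(1-\mu_m)=O(1),\qquad n^{1/3}(1-\mu_{m+1})\to\infty,\tag{1.1}$$
$$\frac1n\sum_{i>m}\frac{\mu_i^2}{(1-\mu_i)^3}\le\beta_0 .\tag{1.2}$$
Both conditions concern the random walk only. Our main result, Theorem 3.1, says that there is then a critical window of width $n^{-1/3}$. Inside it the rescaled component sizes converge to $\mathbf X^*$ if $m=1$. If $m\ge2$, their limit points are interacting multiplicative coalescents with $m$ classes.

Borgs, Chayes, van der Hofstad, Slade and Spencer [7] showed that a triangle condition for percolation gives critical components of order $n^{2/3}$. In [8] they used Fourier analysis to deduce that condition from (1.2), with $m=1$, on the groups $\mathbb Z_r^d$.

The scaling limit was found for the hypercube by Blanc-Renaudie, Broutin and Nachmias [5]. Their theorem also covers a class of transitive graphs with diverging degree, mixing time $O(n^{1/15})$, and a critical point known in advance to high precision. Blanc-Renaudie and Nachmias [6] then treated high-dimensional tori. For random graphs without local geometry, see [4] on the standard limit and [9, 10] on interacting ones. Theorem 3.1 allows any symmetry group, assumes nothing about the critical point, and reaches the scale $n^{1/3}$ at which the limit changes.

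The proof has two parts.

- Theorem 2.1 shows that a bounded percolation triangle diagram, however large, implies Aldous' limit whenever the two-point function has only one eigenvalue of order $n^{1/3}$. Sprinkling over barely subcritical clusters is taken from [4, 5]. The idea that the matrix of merger rates contracts to rank one is from [6].
- Theorem A.3 is a two-sided infrared bound on general transitive networks. Running the lace expansion outside the Euclidean setting is a problem mentioned by Hutchcroft [14].

Section 1.1 defines the limits and gives a comparison lemma. Theorem 2.1 occupies Section 2, the main theorem is proved in Section 3, and Section 4 has examples. The infrared bound is in the appendix.

We write $\lesssim$ and $\asymp$ for bounds up to constants that do not depend on $n$. For matrices, $\le$ is the entrywise order and $\preceq$ is the order of quadratic forms. The Euclidean and operator norms are written $\|\cdot\|$, and the Hilbert–Schmidt norm $\|\cdot\|_{\rm HS}$. For sets $B,C$ we put $f(B)=\sum_{v\in B}f(v)$ and $W(B,C)=\sum_{v\in B,w\in C}W(v,w)$.

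### 1.1 Merging at prescribed rates and a comparison lemma

Let $y\in l^2$ be a vector of masses and $W\ge0$ a symmetric matrix, whose diagonal is ignored. Let $\mathcal G(y,W)$ be the graph in which $i\ne j$ are joined independently with probability $1-e^{-W_{ij}}$. Let $\mathbf Z(y,W)$ list its component masses in decreasing order. We use three results of [2], namely Lemma 17 and Propositions 4 and 5.

- **(A1)** If $\mathbf z'$ arises from $\mathbf z$ by merging or adding blocks, then $\|\mathbf z'-\mathbf z\|^2\le\|\mathbf z'\|^2-\|\mathbf z\|^2$.
- **(A2)** If $\sum z_i^3/\|z\|^6\to1$, $\max z_i/\|z\|^2\to0$ and $q-\|z\|^{-2}\to\lambda$, then $\mathbf Z(z,qzz^T)\to\mathbf X^*(\lambda)$ in law.
- **(A3)** The multiplicative coalescent is a Feller process on $l^2_\searrow$.

Let $\mathbf u=(u_{ll'})_{l\ne l'}$ be a symmetric non-negative $m\times m$ array. Take $m$ independent copies of $\mathbf X^*(\lambda)$. Join a block of mass $x$ in copy $l$ to a block of mass $y$ in copy $l'\neq l$ with probability $1-e^{-u_{ll'}xy}$, independently over pairs. The ordered component masses form the interacting multiplicative coalescent $\boldsymbol\zeta(\lambda,\mathbf u)$. The object in [15] is the case of constant $\mathbf u$.

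**Lemma 1.1.** *Let $y,q,W,W'$ depend on $n$, with $W'\le qyy^T$. Suppose that $\|\mathbf Z(y,W')\|$ is tight and*
$$\big(1+(q+q^2)\|y\|^2\big)\,\|W-W'\|_{\rm HS}\to0 .$$
*Then there is a coupling in which $\|\mathbf Z(y,W)-\mathbf Z(y,W')\|\to0$ in probability.*

*Proof.* Couple both graphs between $\mathcal G^-=\mathcal G(y,W\wedge W')$ and $\mathcal G^+=\mathcal G(y,W\vee W')$. Let $S^\pm$ be the sums of their squared component masses. By (A1) it is enough to show that $S^+-S^-\to0$ on the event $\{S^-\le M\}$, for each fixed $M$.

Put $T=I+q(1+qM)yy^T$. In $\mathcal G^-$ we have
$$\mathbb P(i\leftrightarrow i',\ j\leftrightarrow j',\ i\not\leftrightarrow j,\ S^-\le M)\le T_{ii'}T_{jj'} .$$
To see this, reveal the graph outside $\{i,i',j,j'\}$. If $i\ne i'$, these two vertices must be joined directly or to a common revealed component. The same holds for $j,j'$, with different edges.

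Let $H=|W-W'|$, and let $\hat H$ be the matrix of the sums $H(\mathcal C,\mathcal C')$ over distinct components of $\mathcal G^-$. Then
$$\mathbb E\big[\|\hat H\|_{\rm HS}^2;S^-\le M\big]\le\operatorname{tr}(THTH)\le\|T\|^2\|H\|_{\rm HS}^2\to0 .$$
A union bound over paths gives $\mathbb E[S^+-S^-\mid\mathcal G^-]\le S^-\sum_{k\ge1}\|\hat H\|^k$, and the claim follows. $\square$

## 2 Convergence under the triangle condition

### 2.1 Notation and statement

Let $C_t(v)$ be the cluster of $v$ at time $t$, and $\mathbf C(t)$ the ordered vector of cluster sizes. Put $\tau_t(v,w)=\mathbb P(w\in C_t(v))$ and $\chi(t)=\mathbb E|C_t(v)|$. The matrix $\tau_t=\mathbb E\sum_C1_C1_C^T$ is positive definite, and its top eigenvalue $\chi(t)$ belongs to the constants. We write $\tau_t^\perp(v,w)=\tau_t(v,w)-\chi(t)/n$. Powers of $\tau_t$ are matrix powers.

**Theorem 2.1.** *Consider a sequence of transitive networks. Suppose that there are a constant $A$ and times $t_*=t_*(n)\le A$ such that*
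$$\chi(t_*)\ge A^{-1}n^{1/3},\qquad\tau_{t_*}^3(v,v)\le A,\qquad\sup_{t\le t_*}\|\tau_t^\perp\|=o(n^{1/3}).$$
*Then there are $a_n,b_n\asymp1$ and $t_n=t_*+O(n^{-1/3})$ such that*
$$\big(a_nn^{-2/3}\,\mathbf C(t_n+\lambda b_nn^{-1/3})\big)_{\lambda\in\mathbb R}\longrightarrow(\mathbf X^*(\lambda))_{\lambda\in\mathbb R}$$
*in the sense of finite-dimensional distributions in $l^2_\searrow$.*

We first collect the known inequalities that we need. Given some of the clusters, the others are the clusters of percolation on the remaining vertices. Hence, in any graph with independent edges and for increasing functions $F_i\ge0$,
$$\mathbb E\Big[\prod_iF_i(C(v_i));\ \text{the }C(v_i)\text{ are distinct}\Big]\le\prod_i\mathbb EF_i(C(v_i)).\tag{2.1}$$
Conditioning on $C_r(v)$ gives, for $r\le t$,
$$\tau_t\le\tau_r+(t-r)\,\tau_rJ\tau_t .\tag{2.2}$$
The tree-graph inequalities [1] and (2.1) give, for each $k\ge2$,
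$$\mathbb E\sum_C|C|^k\lesssim n\chi(t)^{2k-3},\qquad\operatorname{Var}\sum_C|C|^k\lesssim n\chi(t)^{4k-3}.\tag{2.3}$$

Next, let $\nabla=\tau_t^3(v,v)$. Hutchcroft [14, Section 1] proves three inequalities for connected unimodular transitive weighted graphs, a class that includes our networks. The first is $\chi'\ge\chi(\chi-\nabla)/(3t^2\nabla^2)$. Together with (2.2) it yields
$$\chi'(t)\asymp\chi(t)^2\quad\text{when }t\le t_*\text{ and }\chi(t)\ge2A.\tag{2.4}$$
The second is
$$\mathbb P(|C_t(v)|\ge j)\le2\,\mathbb P(|C_r(v)|\ge j)+4r^{-1}(t-r)^2\chi(r),\qquad0<r\le t.\tag{2.5}$$
The third is $\sum_w\tau_t^2(v,w)^3\le\sum_w\tau_t(v,w)\tau_t^2(v,w)\tau_t^3(v,w)\le\nabla^2$. Put $h_B=\tau_t1_B$. The three trees in the four-point tree-graph inequality produce exactly these sums, so
$$\mathbb E\big[|C_t(v)|\,h_{C_t(v)}(v)^2\big]\le3\nabla^2\chi(t).\tag{2.6}$$

Finally, consider any finite graph with independent edges, and let $M$ be the least integer with $\mathbb P(\max_C|C|\ge M)\le1/e$. By [13, Theorem 2.2], $\mathbb P(|C(v)|\ge\alpha M)\lesssim e^{-c\alpha}\,\mathbb P(|C(v)|\ge M)$ for $\alpha\ge1$, with universal constants. Thus $\mathbb E|C(v)|\lesssim\mathbb E[|C(v)|\wedge M]$. On $O(n)$ vertices it follows that
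$$\max_v\mathbb E\big[|C(v)|\wedge n^{2/3}\big]\lesssim n^{1/3}\quad\Longrightarrow\quad\max_v\mathbb E|C(v)|\lesssim n^{1/3},\tag{2.7}$$
because the left side gives $M\lesssim n^{2/3}$ by Markov's inequality.

### 2.2 Auxiliary statements and proof of Theorem 2.1

**Lemma 2.2.** *For $t\le t_*+O(n^{-1/3})$ and $k\ge1$ we have $\mathbb E[|C_t(v)|\wedge k]\lesssim\sqrt k$ and $\chi(t)\lesssim n^{1/3}$. If also $\chi(t)\to\infty$, then $\mathbb E\sum_C|C|^3\asymp n\chi(t)^3$.*

*Proof.* For $4A^2\le k\le\chi(t_*)^2$ choose $r$ with $\chi(r)=\sqrt k$. We may assume $t>r$. Then $r\ge1/2$, and $t-r\lesssim k^{-1/2}$ by (2.4). Summing (2.5) over $j\le k$ gives the first bound in this range. Now (2.7) gives the second bound, and with it the first for all $k$.

For the last claim, use (2.3) and the inequality $|C|\le|C|\wedge k+|C|^2/k$, with $k$ a small multiple of $\chi(t)^2$. $\square$

Put $\xi=n^{-1}+n^{-1/3}\sup_{t\le t_*}\|\tau_t^\perp\|$ and $N=\log(1/\xi)\to\infty$. We write $o^*(1)$ for a quantity that is smaller than every power of $1/N$. Since $\operatorname{tr}\tau_t^3\le An$,
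$$\|(\tau_t^\perp)^2\|_{\rm HS}\le(\xi n^{1/3}\cdot An)^{1/2}=o^*(1)\,n^{2/3},\qquad t\le t_*.\tag{2.8}$$

Define $s$ by $\chi(s)=(n/N)^{1/3}$, and abbreviate $\chi=\chi(s)$, $\tau=\tau_s$. The clusters at time $s$ will be called *blobs*. For distinct blobs $B,C$ set
$$x_B=|B|/\chi^2,\qquad D(B,C)=J(B,C)/\chi,\qquad D(B,B)=0.$$
At time $s+u/\chi$ the blobs have merged according to $\mathcal G(x,uD)$.

A blob is *large* if $x_B\ge1/N$, and *small* otherwise. By (2.3) and Lemma 2.2,
$$\mathbb E\sum_Bx_B^k\lesssim N\ \ (k\ge2),\qquad\mathbb E\sum_{B\text{ small}}x_B^2\lesssim N^{1/2},\qquad\frac1N\sum_{B\text{ large}}x_B^2\xrightarrow{\mathbb P}1.\tag{2.9}$$

**Lemma 2.3.** *Let $K=\mathbb E\sum_{B\text{ large}}1_B1_B^T$. Then $K(v,w)\lesssim\chi/n+H(v,w)$, where $H\ge0$ and $\|H\|_{\rm HS}=o^*(1)\chi$. In particular $\|K\|_{\rm HS}\lesssim\chi$.*

*Proof.* Let $k=\chi^2/N$ and $\chi(r)=\sqrt k$, so that $s-r\lesssim k^{-1/2}$. Mark each vertex independently with probability $1-e^{-1/k}$. A large blob contains a mark with probability at least $1-1/e$.

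Suppose that $v\leftrightarrow w$ at time $r$ and that their blob contains a mark. Then some vertex on the path from $v$ to $w$ has a disjoint connection to a mark at time $s$. By Lemma 2.2, such a connection has probability $\lesssim k^{-1/2}$. The BK inequality and (2.2) therefore give
$$K\lesssim(\tau_s-\tau_r)+k^{-1/2}\tau_r^2\lesssim k^{-1/2}(\tau_rJ\tau_s+\tau_r^2).$$
The constant eigenvector contributes $O(\chi/n)$ to each entry. The remainder is $k^{-1/2}(\tau_r^\perp J\tau_s^\perp+(\tau_r^\perp)^2)$. Its Hilbert–Schmidt norm is $o^*(1)\chi$, by Hölder's inequality and (2.8). $\square$

We now discard some of the rates. Let $\tilde D(B,C)=D(B,C)$ if $B$ and $C$ are both large and
$$D(B,C)\le N^{-0.6}\min(x_B,x_C),$$
and let $\tilde D(B,C)=0$ otherwise.

**Lemma 2.4.** *We have $\mathbb E\sum_{B,C}x_Bx_C(D-\tilde D)(B,C)\lesssim N^{0.61}$. With probability tending to one, $\sum_C\tilde D(B,C)^2\lesssim x_B^2/N$ for all $B$.*

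*Proof.* Condition on a blob $B$, and possibly on some others. The sum over the remaining blobs satisfies
$$\mathbb E\Big[\sum_CD(B,C)x_C\ \Big|\ B,\dots\Big]\le x_B.\tag{2.10}$$
Similarly, the conditional mean of $\sum_{C\text{ large}}D(B,C)^2$ is at most
$$\rho(B):=\chi^{-2}\langle J1_B,KJ1_B\rangle\lesssim x_B^2/N+e(B),\qquad e(B):=\chi^{-2}\langle J1_B,HJ1_B\rangle .$$
Here $\mathbb E\sum_{B\text{ large}}e(B)=\chi^{-2}\operatorname{tr}(JHJK)=o^*(1)$. Hence $\mathbb E\sum_{B,C\text{ large}}D(B,C)^2\lesssim1$.

By (2.9) and (2.10), pairs containing a small blob or a blob with $x_B>N^{0.01}$ contribute $O(N^{1/2})$ to the first claim. Every other discarded pair satisfies $x_Bx_CD(B,C)\le N^{0.61}D(B,C)^2$. This proves the first claim.

With probability tending to one, every large blob has $e(B)\le N^{-3}$. Condition on such a blob, and put $X_C=N^{1.2}x_B^{-2}\tilde D(B,C)^2\in[0,1]$. Expanding the product below and using (2.1), we get
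$$\mathbb E\big[2^{\sum_CX_C}\mid B\big]\le\mathbb E\Big[\prod_C(1+X_C)\ \Big|\ B\Big]\le\exp\big(N^{1.2}x_B^{-2}\rho(B)\big)=e^{O(N^{0.2})}.$$
So $\sum_CX_C\lesssim N^{0.2}$ except with probability $e^{-N^{0.2}}$. The expected number of large blobs is at most $N^3$, and a union bound finishes the proof. $\square$

The *pruned process* keeps only the large blobs and lets them merge at rates $\tilde D$. Let $S(t)$ and $\tilde S(t)$ be the sums of squared cluster sizes in the original and pruned processes.

**Lemma 2.5.** *For $s\le t\le t_*+O(n^{-1/3})$ we have $\mathbb E[S(t)-\tilde S(t)]\lesssim\chi^2\chi(t)^2N^{0.61}$. This is $o(n^{4/3})$.*

*Proof.* Pairs of vertices in a common small blob contribute $O(\chi^4N^{1/2})$. Any other pair counted by $S-\tilde S$ is joined by a self-avoiding path of blobs that uses a discarded edge, say between $B$ and $C$.

Condition on $B$ and $C$. The first vertex either lies in $B$, or is connected off $B\cup C$ to an edge that leaves $B$ and arrived after time $s$. The same holds, disjointly, for the second vertex and $C$. By the BK inequality, the expected number of such pairs is at most
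$$(t-s)J(B,C)\,|B||C|\,\big(1+(t-s)\chi(t)\big)^2 .$$
Now use $t-s\lesssim1/\chi$ and Lemma 2.4. The last claim follows from $\chi(t)\lesssim n^{1/3}$ and $0.61<2/3$. $\square$

From now on $x$ and $\tilde D$ are indexed by the large blobs. The next lemma rules out a division of the blobs into types that rarely touch each other. Its second step adapts an argument of [14].

**Lemma 2.6.** *Let $\alpha_1\ge\alpha_2$ be the two largest eigenvalues of $\tilde D$. Then $1/\alpha_1$ and $1/(\alpha_1-\alpha_2)$ are tight.*

*Proof.* Define a measure of bounded total mass by $\nu(F)=N^{-2}\,\mathbb E\sum x_B^2x_{B'}^2F(B,B')$, where the sum runs over distinct large blobs. Put $\varpi=\chi|B||B'|/n$. Then
$$\nu(F/\varpi)=(n\chi^3)^{-1}\,\mathbb E\sum|B||B'|F(B,B').$$
Say that $F$ is *bounded below* if $\lim_{\theta\to0}\limsup_n\nu(F<\theta)=0$.

*Step 1.* Condition on $B$, then apply Cauchy–Schwarz, Lemma 2.3 and (2.8):
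$$\nu\Big(\frac{|\tau^\perp(B,B')|}{\varpi}\Big)\le\frac{\sqrt n}{n\chi^2}\,\mathbb E\sum_{B\text{ large}}|B|\,\|\tau^\perp1_B\|\le\chi^{-3/2}\big(\operatorname{tr}K(\tau^\perp)^2\big)^{1/2}\to0 .$$
Thus $\tau(B,B')/\varpi\to1$ in $\nu$-measure.

*Step 2.* Let $\tau^\circ$ be the two-point function at time $s$ with the vertices of $B\cup B'$ removed. Put
$$I_j=\sum_{v\in B,\,v'\in B'}h_B(v)^j\,(J\tau^\circ J)(v,v')\,h_{B'}(v')^j .$$
Cut a path from $B$ to $B'$ at its last visit to $B$ and at its next visit to $B'$. The BK inequality gives
$$\tau(B,B')\le s\sum_{v\in B,\,v'\in B'}h_B(v)J(v,v')h_{B'}(v')+s^2I_1 .$$
Note that $h_B\ge1$ on $B$. By (2.1) and (2.6), the first term divided by $\varpi$ has $\nu$-integral $O(1/\chi)$, and $\nu(I_2/\varpi)\lesssim1$. Since $I_1\le LI_0+I_2/L$ for every $L>0$, Step 1 shows that $Y_0:=I_0/\varpi$ is bounded below.

*Step 3.* Put $Y=N\,D^2(B,B')/(x_Bx_{B'})$, where $D^2$ is the matrix square over all blobs. Define $\tilde Y$ in the same way from $\tilde D$. Then $\mathbb E[Y\mid B,B']=Y_0$.

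The variable $\tilde Y$ is a sum, over intermediate blobs, of terms that are at most $N^{-0.2}$. Applying (2.1) outside $B\cup B'$ gives $\mathbb E[\tilde Y^2\mid B,B']\le Y_0^2+N^{-0.2}Y_0$. By Chebyshev's inequality,
$$\mathbb P(\tilde Y<Y_0/2\mid B,B')\le\frac4{Y_0}\Big(N^{-0.2}+2\,\mathbb E[Y-\tilde Y\mid B,B']\Big).$$
By (2.10) and Lemma 2.4,
$$\nu(Y-\tilde Y)\le\frac2N\,\mathbb E\sum_{B,C}x_Bx_C(D-\tilde D)(B,C)\to0.$$
Hence $\tilde Y$ is bounded below.

*Step 4.* Let $\bar x=x/\|x\|$. By Step 3 and (2.9), for each $\delta>0$ there is $\theta>0$ for which the following holds with probability at least $1-\delta$ when $n$ is large. The inequality $\tilde D^2(B,B')\ge\theta\bar x_B\bar x_{B'}$ fails only on a set of pairs with $\sum\bar x_B^2\bar x_{B'}^2\le\delta$. In particular $\alpha_1^2\ge\theta(1-\delta)$, so $1/\alpha_1$ is tight.

It remains to treat the case $\alpha_2\ge\alpha_1/2\ge c$ for a fixed $c>0$. Take a unit vector $f\perp\bar x$ in the span of the first two eigenvectors. Then $f=\tilde Dg$ with $\|g\|\le1/c$. The row bound of Lemma 2.4 gives $|f|\le L\bar x$, where $L$ does not depend on $\delta$. Consequently $\langle f^+,\bar x\rangle=\langle f^-,\bar x\rangle\ge1/(2L)$, and
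$$\alpha_1^2-\alpha_2^2\ge\langle|f|,\tilde D^2|f|\rangle-\langle f,\tilde D^2f\rangle=4\langle f^+,\tilde D^2f^-\rangle\ge\theta\,(L^{-2}-4L^2\delta).$$
Choose $\delta$ small, and note that $\alpha_1\le\|\tilde D\|_{\rm HS}\lesssim1$. $\square$

Outside an event of arbitrarily small probability, the blobs therefore satisfy the assumptions of the next lemma, in which they are regarded as fixed.

**Lemma 2.7.** *Suppose that $\|x\|^2\asymp N$, $\sum x_i^4\lesssim N$, $\sum_j\tilde D_{ij}^2\lesssim x_i^2/N$, $\alpha_1\gtrsim1$ and $\alpha_1-\alpha_2\gtrsim1$. Let $\psi\ge0$ be the top unit eigenvector of $\tilde D$, and put $\omega=\langle x,\psi\rangle$. Then $\omega\asymp\sqrt N$.*

*Let $u$ satisfy $\varepsilon:=1-u\alpha_1\asymp N^{-1/4}$. Then the two-point matrix $T$ and the components $\mathcal C$ of $\mathcal G(x,u\tilde D)$ satisfy*

1. $\|T-\varepsilon^{-1}\psi\psi^T\|\lesssim\varepsilon^{-1/2}$;
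2. $\sum_{\mathcal C}x(\mathcal C)^2=\omega^2\varepsilon^{-1}\big(1+O_{\mathbb P}(\varepsilon^{1/2})\big)$;
3. $\mathbb E\sum_{\mathcal C}\big(\psi(\mathcal C)-x(\mathcal C)/\omega\big)^2\lesssim1$;
4. $\mathbb E\sum_{\mathcal C\ne\mathcal C'}\big(\tilde D(\mathcal C,\mathcal C')-\alpha_1\psi(\mathcal C)\psi(\mathcal C')\big)^2\lesssim\varepsilon^{-1}$.

*Proof.* We drop the tilde. The row bound gives $\psi\lesssim x/\sqrt N$, and hence $\omega\asymp\sqrt N$.

For now let $u<1/\alpha_1$ be arbitrary, and put $R=(I-uD)^{-1}$. Counting paths shows that $Q:=R-T\ge0$. The spectral gap gives $\|R-\varepsilon^{-1}\psi\psi^T\|\lesssim1$. From $R=I+uD+u^2DRD$, from $RDR=D+uDR(R+I)D$ and from the row bound, we obtain
$$Rx\lesssim\frac x\varepsilon,\qquad R\le I+uD+O\Big(\frac1{N\varepsilon}\Big)xx^T,\qquad RDR\le D+O\Big(\frac1{N\varepsilon^2}\Big)xx^T.\tag{2.11}$$
Let $\Theta_{ab}=R_{ab}(RDR)_{ab}$. Multiply out the last two bounds, and use $\sum x_ax_bD_{ab}^2\lesssim1$, $\sum x_a^2D_{ab}x_b^2\lesssim N$ and $\sum x_a^3\lesssim N$. This gives $\langle x,\Theta x\rangle\lesssim\varepsilon^{-3}$.

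We next use the argument of Aizenman and Newman [1]. Differentiating in $u$,
$$T'_{kl}=\sum_{i,j}D_{ij}\,\mathbb P(k\leftrightarrow i,\ j\leftrightarrow l,\ i\not\leftrightarrow j).$$
Removing the component $\mathcal C$ of $i$ lowers $\mathbb P(j\leftrightarrow l)$ by at most $\sum_{b\in\mathcal C}T_{jb}T_{bl}$. The three-point tree-graph bound then gives
$$T'\ge TDT-R\Theta R.\tag{2.12}$$
Since $R'=RDR$, it follows that $Q'\le QDR+RDQ+R\Theta R$.

Fix $u$, and put $g=R(u)x$. For $r\le u$ put $f_r=x+(u-r)Dg\ge0$. Then $R(r)f_r=g$, so
$$\frac d{dr}\langle f_r,Q(r)f_r\rangle\le\langle g,\Theta(r)g\rangle\lesssim\varepsilon^{-2}(1-r\alpha_1)^{-3}.$$
Integration gives $\langle x,Qx\rangle\lesssim\varepsilon^{-4}$. For $\varepsilon\asymp N^{-1/4}$ this reads
$$\langle x,Qx\rangle\lesssim N,\qquad\langle\psi,Q\psi\rangle\lesssim1.\tag{2.13}$$

(1) By (2.11), the matrix $Q_1=(Q-uD)^+$ is $\lesssim xx^T/(N\varepsilon)$. So $\|Q_1\|_{\rm HS}^2\lesssim1/\varepsilon$ by (2.13). Also $\|Q-Q_1\|\le\|uD\|\le1$.

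(2) The mean is $\langle x,Tx\rangle=\omega^2/\varepsilon+O(N)$. By (2.1) and the tree-graph bound, the variance is at most $3\|R\|\sum g_a^4\lesssim N\varepsilon^{-5}\asymp N^2/\varepsilon$.

(3) The vector $f=\psi-x/\omega$ is orthogonal to $\psi$, and $|f|\lesssim x/\sqrt N$. So $\langle f,Tf\rangle\le\langle f,Rf\rangle+\langle|f|,Q|f|\rangle\lesssim1$.

(4) Expand the square and use (2.1). The expectation is at most
$$\operatorname{tr}\big((RD)^2\big)-2\alpha_1\langle\psi,T'\psi\rangle+\alpha_1^2\varepsilon^{-2}.$$
The trace equals $\alpha_1^2\varepsilon^{-2}+O(1)$. Now apply (2.12), writing $T\psi=\psi/\varepsilon-Q\psi$ and using $\langle Q\psi,DQ\psi\rangle\ge0$:
$$\langle\psi,T'\psi\rangle\ge\frac{\alpha_1}{\varepsilon^2}-\frac{2\alpha_1}\varepsilon\langle\psi,Q\psi\rangle-\frac{\langle\psi,\Theta\psi\rangle}{\varepsilon^2}=\frac{\alpha_1}{\varepsilon^2}-O(\varepsilon^{-1}).\qquad\square$$

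*Proof of Theorem 2.1.* Put $\gamma=N^{-1/12}$. For $i=1,2$ define $s_i$ by $\chi(s_i)=i\gamma n^{1/3}=iN^{1/4}\chi$. Put $u_i=(s_i-s)\chi$ and $\varepsilon_i=1-u_i\alpha_1$.

*Step 1: the merger rate is deterministic.* By (2.3) and Lemma 2.5,
$$\chi^{-4}\tilde S(s_i)=iN^{5/4}\big(1+O_{\mathbb P}(N^{-1/8})\big).\tag{2.14}$$
Apply Lemma 2.7(2) with $\varepsilon$ equal to a small and to a large multiple of $N^{-1/4}$. Since $\tilde S$ is increasing, (2.14) forces $\varepsilon_i\asymp N^{-1/4}$ outside an event of arbitrarily small probability.

We may therefore apply Lemma 2.7 at $u_1$ and $u_2$. Part (2) and (2.14) give $\varepsilon_i/\omega^2=i^{-1}N^{-5/4}(1+O_{\mathbb P}(N^{-1/8}))$. Subtracting these two relations, we find
$$\frac{N\alpha_1}{\omega^2}=\kappa_n\big(1+O_{\mathbb P}(N^{-1/8})\big),\qquad\kappa_n:=\frac{N^{-1/4}}{2(u_2-u_1)}.$$
The number $\kappa_n$ is deterministic, and $\kappa_n\asymp1$ by (2.4).

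*Step 2: the state at time $s_1$.* Give each pruned cluster $\mathcal C$ at time $s_1$ the mass $y_{\mathcal C}=n^{-2/3}|\mathcal C|$. At time $s_1+rn^{-1/3}$ the pruned process is $\mathcal G(y,rW)$, where $W(\mathcal C,\mathcal C')=N^{-1/3}\tilde D(\mathcal C,\mathcal C')$. By Step 1 and parts (3) and (4) of Lemma 2.7,
$$\|y\|^2=\gamma\big(1+O_{\mathbb P}(\gamma^{3/2})\big),\qquad\|W-\kappa_nyy^T\|_{\rm HS}=O_{\mathbb P}(\gamma^{5/2}),\tag{2.15}$$
with diagonals ignored.

Define $a_n$ by $\mathbb E\sum_C|C|^3=a_n^3\gamma^3n^2$ at time $s_1$. Lemma 2.2 gives $a_n\asymp1$. By (2.3), the sum of cubes is concentrated, and the largest cluster has size $o_{\mathbb P}(\gamma^{3/2}n^{2/3})$ (take $k=8$). Pruning lowers the sum of cubes by at most $2\max_C|C|\cdot(S-\tilde S)$. Hence
$$\sum y_{\mathcal C}^3=a_n^3\gamma^3(1+o_{\mathbb P}(1)),\qquad\max y_{\mathcal C}=o_{\mathbb P}(\gamma).$$

*Step 3: the limit.* Let $z=a_ny$ and $r=(\gamma^{-1}+\lambda a_n^2)/\kappa_n$. Then $r\kappa_nyy^T=qzz^T$, where $q=\|z\|^{-2}+\lambda+o_{\mathbb P}(1)$. By (A2) and (A3), $\mathbf Z(z,qzz^T)\to\mathbf X^*(\lambda)$ in law, jointly for finitely many $\lambda$.

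By (2.15), $\|rW-qzz^T\|_{\rm HS}=O_{\mathbb P}(\gamma^{3/2})$, while $q^2\|z\|^2=O_{\mathbb P}(1/\gamma)$. So Lemma 1.1 applies, and the same exponential clocks can be used for all $\lambda$. This proves the asserted convergence for the pruned process, with
$$t_n=s_1+\frac{n^{-1/3}}{\gamma\kappa_n},\qquad b_n=\frac{a_n^2}{\kappa_n}.$$

It remains to locate $t_n$. Suppose that $n^{1/3}(t_n-t_*)\to\infty$ along a subsequence. Since $\|\mathbf X^*(\lambda)\|\to0$ as $\lambda\to-\infty$, we get $\tilde S(t_*)=o_{\mathbb P}(n^{4/3})$. Then $S(t_*)=o_{\mathbb P}(n^{4/3})$ by Lemma 2.5. This contradicts $\mathbb ES(t_*)\gtrsim n^{4/3}$ and $\mathbb ES(t_*)^2\lesssim n^{8/3}$.

If instead $n^{1/3}(t_n-t_*)\to-\infty$, then (2.4) gives $\chi(t_n)=o(n^{1/3})$, which contradicts $\mathbf X^*(0)\ne0$.

Thus $t_n=t_*+O(n^{-1/3})$. Lemma 2.5 and (A1) now transfer the convergence to the original process. $\square$

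## 3 Scaling limit of near-critical percolation on transitive graphs

**Theorem 3.1.** *There is an absolute constant $\beta_0>0$ with the following property. For every sequence of transitive networks satisfying (1.1) and (1.2), there are $t_n,a_n,b_n,c_n\asymp1$ such that*
$$\mathbf X^{(n)}(\lambda)=a_nn^{-2/3}\,\mathbf C(t_n+\lambda b_nn^{-1/3})$$
*behaves as follows.*

1. *If $m=1$, then $\mathbf X^{(n)}\to\mathbf X^*$ in the sense of finite-dimensional distributions in $l^2_\searrow$.*
2. *If $m\ge2$, then for large $n$ the set $V$ splits into $m$ classes $V_1,\dots,V_m$ of equal size, for which the numbers*
$$u^{(n)}_{ll'}=c_nn^{-2/3}J(V_l,V_{l'}),\qquad l\ne l',$$
*are bounded. Along any subsequence on which $\mathbf u^{(n)}\to\mathbf u$, and for every $\lambda\in\mathbb R$, we have $\mathbf X^{(n)}(\lambda)\to\boldsymbol\zeta(\lambda,\mathbf u)$ in law in $l^2_\searrow$.*

We first recover the classes from the spectrum, by the embedding familiar from spectral clustering. Transitivity makes the resulting partition exactly invariant.

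**Lemma 3.2.** *Assume (1.1). For large $n$ there is a $\Gamma$-invariant partition of $V$ into $m$ classes such that the total weight $\varrho$ from a vertex to the other classes is $O(n^{-1/3})$.*

*Proof.* We may assume $m\ge2$. Let $\varphi_1=1,\varphi_2,\dots,\varphi_m$ be the first eigenvectors of $J$, orthonormal for the uniform probability measure. Put $\Phi=(\varphi_1,\dots,\varphi_m)$. Their span is $\Gamma$-invariant. Hence $|\Phi(v)|^2=m$ for all $v$, and $|\Phi(v)-\Phi(w)|$ is invariant.

The $\varphi_i$ are bounded, so each product $\varphi_i\varphi_j$ has Dirichlet energy $O(n^{-1/3})$. By (1.1), its $L^2$ distance from the span tends to zero.

Let $\pi$ be a limit point of the empirical law of $\Phi$. In $L^2(\pi)$ the coordinate functions are orthonormal, and they span an algebra containing the constants. By the Stone–Weierstrass theorem, $L^2(\pi)$ has dimension $m$. Therefore $\pi$ has exactly $m$ atoms, and they are orthogonal vectors of length $\sqrt m$.

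Fix a small $\delta>0$. The proportion of vertices $w$ with $|\Phi(w)-\Phi(v)|\le\delta$ does not depend on $v$. It is bounded below, as one sees by taking $\Phi(v)$ near an atom. So for large $n$ *every* $\Phi(v)$ lies within $2\delta$ of an atom.

It follows that $|\Phi(v)-\Phi(w)|<1$ is an invariant equivalence relation with $m$ classes. Finally,
$$\varrho\le\sum_wJ(v,w)|\Phi(v)-\Phi(w)|^2=2\sum_{i\le m}(1-\mu_i).\qquad\square$$

*Proof of Theorem 3.1.* Let $\beta_0=\beta_1/4$, where $\beta_1$ is the constant of Theorem A.3.

*Step 1: a single class.* Write $J=(1-\varrho)J^{\rm in}+J^{\rm out}$, where $J^{\rm in}$ consists of $m$ isomorphic transitive networks, one on each class. Since $\|J-J^{\rm in}\|\le2\varrho$, corresponding eigenvalues differ by $O(n^{-1/3})$. So each class satisfies (1.1) with $m=1$, and for large $n$ it satisfies (1.2) with $m=1$ and constant $3\beta_0$.

From now on $n$ denotes the size of a class, and time is measured by the clock of $J^{\rm in}$. This changes the constants only by bounded factors.

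Define $t_*$ by $\chi(t_*)^3=\beta_0n$ within a class. Theorem A.3 gives $t_*\le2$, a bounded triangle diagram, and $\|\tau_t^\perp\|=o(n^{1/3})$ for $t\le t_*$. So Theorem 2.1 applies to each class. This proves part 1.

For part 2 we keep the notation of Section 2 within each class, and fix $t=t_n+\lambda b_nn^{-1/3}$. The inter-class edges are independent of the classes. They have rates $n^{-1/3}U$, where
$$U=\frac{n^{1/3}t}{1-\varrho}\,J^{\rm out}$$
has bounded row sums. We work along a subsequence on which $a_n^{-2}n^{-1}U(V_l,V_{l'})\to u_{ll'}$. This identifies $c_n$.

*Step 2: pruning.* Mark each vertex with probability $1-e^{-h}$, where $h=n^{-2/3}$. Let $M$ be the probability that the cluster of a given vertex in the whole network contains a mark. Condition on the cluster of that vertex within its class. Jensen's inequality and Lemma 2.2 give, for a constant $c$,
$$M\le\mathbb E\big[1-\exp\big(-|C_t(v)|(h+cn^{-1/3}M)\big)\big]\lesssim(h+n^{-1/3}M)^{1/2}.$$
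So $M\lesssim n^{-1/3}$. By (2.7), the expected cluster size in the whole network is $O(n^{1/3})$.

Prune each class as before, and also discard the inter-class edges that touch a small blob. The proof of Lemma 2.5 applies to the whole network, with $1+(t-s)\chi(t)$ replaced by $O(N^{1/3})$. The newly discarded edges contribute
$$\lesssim N^{2/3}n^{-1/3}\,\mathbb E\sum_{B\text{ small},\,B'}|B||B'|\,U(B,B')\lesssim n^{4/3}N^{-1/2}.$$
So pruning changes the sum of squared sizes by $o_{\mathbb P}(n^{4/3})$.

*Step 3: the inter-class rates are multiplicative.* Fix $l\ne l'$, and use primes for objects in class $l'$. For large blobs put $\hat U(B,B')=U(B,B')/\chi$. By independence and Lemma 2.3,
$$\mathbb E\|\hat U\|_{\rm HS}^2=\chi^{-2}\operatorname{tr}(KUK'U^T)\lesssim1 .$$
Write $\hat U=\langle\psi,\hat U\psi'\rangle\,\psi\psi'^T+\hat U_0$, so that $\langle\psi,\hat U_0\psi'\rangle=0$. For the pruned clusters at time $s_1$, Lemma 2.7(1) gives
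$$\mathbb E\Big[\sum_{\mathcal C,\mathcal C'}\hat U_0(\mathcal C,\mathcal C')^2\ \Big|\ \text{blobs}\Big]=\operatorname{tr}(T\hat U_0T'\hat U_0^T)=O_{\mathbb P}(N^{3/8}).$$
Together with Lemma 2.7(3), this shows that for some random $\eta=O_{\mathbb P}(1)$,
$$\sum_{\mathcal C,\mathcal C'}\big(n^{-1/3}U(\mathcal C,\mathcal C')-\eta\,y_{\mathcal C}\,y_{\mathcal C'}\big)^2=o_{\mathbb P}(\gamma^2).\tag{3.1}$$

To identify $\eta$, let $\chi_1=\chi(s_1)=\gamma n^{1/3}$, and consider
$$\Xi=\sum_{v\in V_l,\,w\in V_{l'}}U(v,w)\,|C_{s_1}(v)|\,|C_{s_1}(w)|,$$
with clusters taken within classes. Its mean is $\chi_1^2U(V_l,V_{l'})$.

Let $\Sigma$ be the covariance matrix of the variables $|C_{s_1}(v)|$ in one class. The Harris inequality, (2.1) and the tree-graph bound give $0\le\Sigma\le\chi_1^3\tau_{s_1}^2+2\chi_1^2\tau_{s_1}^3$. So $\|\Sigma\|_{\rm HS}\lesssim\chi_1^5$ by (2.8), and
$$\operatorname{Var}\Xi\lesssim n\chi_1^2\|\Sigma\|+\|\Sigma\|_{\rm HS}^2=o\big((n\chi_1^2)^2\big).$$
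Pruning lowers the mean of $\Xi$ by $O(\chi_1\mathbb E[S(s_1)-\tilde S(s_1)])=o(n\chi_1^2)$.

Now pair the matrix in (3.1) with $yy'^T$, and use (2.15). This gives
$$\eta=n^{-1}U(V_l,V_{l'})+o_{\mathbb P}(1)=a_n^2u_{ll'}+o_{\mathbb P}(1).$$

*Step 4: conclusion.* Give the pruned clusters at time $s_1$ the masses $z=a_ny$. Compare their true rates with the rates $qz_{\mathcal C}z_{\mathcal C'}$ within a class and $u_{ll'}z_{\mathcal C}z_{\mathcal C'}$ between classes. By (2.15) and (3.1), the two rate matrices differ by $o_{\mathbb P}(\gamma)$ in Hilbert–Schmidt norm. By Lemma 1.1, it suffices to prove convergence for the comparison graph.

In that graph, first perform the mergers within classes. The result is $m$ independent vectors, each converging in law to $\mathbf X^*(\lambda)$. By Skorokhod's theorem we may assume that they converge almost surely.

The inter-class mergers are continuous in these vectors. For constant $\mathbf u$ this is [15, Proposition 2.1]. In general they are dominated by a multiplicative coalescent, so (A3) gives tightness. By Lemma 1.1, keeping only the edges among the $k$ largest blocks of each class causes an error that vanishes as $k\to\infty$, uniformly in $n$. For finite $k$ continuity is immediate. The limit is $\boldsymbol\zeta(\lambda,\mathbf u)$. $\square$

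## 4 Concluding remarks

#### Examples

If $n^{-1}\sum_{i\ge2}\mu_i^2(1-\mu_i)^{-3}\to0$, then (1.1) holds automatically with $m=1$. This single condition therefore implies Aldous' limit on transitive graphs. It holds, for instance, whenever the degree is much larger than the cube of the relaxation time, because $n^{-1}\sum\mu_i^2=1/\Delta$. Condition (1.2) is verified in [8] for the hypercube and for high-dimensional tori.

Next, let $\mathsf P$ be the lazy walk on any sequence of transitive graphs with $\mathsf P^k(v,v)-1/n\lesssim k^{-d/2}$ for some $d>6$. Let $J$ be $\mathsf P^L$ with its diagonal removed and its rows renormalised. The identity $\mu^2(1-\mu)^{-3}=\sum_{k\ge2}\binom k2\mu^k$ gives (1.2) for a large fixed $L$, and the relaxation time is $O(n^{2/d})$. Thus sufficiently spread-out percolation has the Erdős–Rényi limit in every spectral dimension above six, for any symmetry group.

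For $m\ge2$, take $m$ copies of one of these networks and join corresponding vertices with weight of order $n^{-1/3}$. The limit is the same as for the stochastic block model of [15], although each vertex now has only one possible neighbour in each other class.

#### What is not proved

Condition (1.2) forces the degree to be large, although it may stay bounded. Theorem 2.1 has no such restriction, but its hypotheses concern percolation.

We do not treat the case in which the number of eigenvalues within $\Lambda n^{-1/3}$ of $1$ is unbounded as $\Lambda\to\infty$. We also do not obtain the metric convergence proved for the hypercube in [5], or the exact centring at $p_c(\mathbb Z^d)$ proved for tori in [6].

## A Appendix

We prove the infrared bound used in Section 3. Throughout, $J$ is an irreducible transitive network and $\tau=\tau_t$.

### A.1 Preliminaries

We use the normalised Schatten norms $\|T\|_q=(n^{-1}\operatorname{tr}|T|^q)^{1/q}$. For $V\times V$ matrices they increase with $q$. The entrywise product is written $\circ$, and "invariant" means $\Gamma$-invariant.

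Let $P(v,w)=1-e^{-tJ(v,w)}$ and $\tilde\tau=P\tau$. The lace expansion of Hara and Slade [12], in the form given in [8, Sections 3 and 4] and [16, Chapter 10], provides matrices $\Pi^{(M)}\ge0$ such that, for $M\ge1$,
$$\tau=\Big(I+\sum_{k=0}^M(-1)^k\Pi^{(k)}\Big)(I+P\tau)+R_M,\qquad|R_M|\le\Pi^{(M)}P\tau .\tag{A.1}$$
They satisfy $\Pi^{(0)}\le\tau\circ\tilde\tau$ and, for $M\ge1$,
$$\begin{aligned}\Pi^{(M)}(o,y)\le\sum\ &\tau(o,u_0)\tau(o,w_0)\tau(u_0,w_0)\prod_{i=1}^M\tilde\tau(u_{i-1},v_i)\tau(w_{i-1},z_i)\\&\times\prod_{i=1}^{M-1}\Psi(v_i,z_i,u_i,w_i)\cdot\tau(v_M,z_M)\tau(v_M,y)\tau(z_M,y).\end{aligned}$$
The sum runs over all indexed vertices, and
$$\Psi(v,z,u,w)=\tau(v,z)\tau(z,u)\tau(u,w)\tau(w,v)+1_{\{v=w\}}\tau(z,u)\sum_a\tau(v,a)\tau(a,z)\tau(a,u).$$
The derivation of these formulas uses only independence of the edges and the BK inequality. The abelian structure enters the cited works later, when the sums are estimated, and it is that step which we replace.

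So $\Pi^{(M)}(o,y)$ is bounded by a sum of at most $2^M$ diagrams. Each has $6M+2$ lines, of which $\max(M,1)$ carry $\tilde\tau$. The remaining lines connect $o$ to $y$.

Each diagram is a ladder. It consists of two rails from $o$ to $y$ and of rungs between them, with some ends of rungs replaced by triangles. We need the following property:
$$\text{after adding an edge from }o\text{ to }y\text{, each diagram is 3-edge-connected.}\tag{A.2}$$
Replacing a vertex of degree three by a triangle preserves this property, so it suffices to consider a plain ladder. Every cut crosses the cycle formed by the rails at least twice. If it does so exactly twice, then it either separates $o$ from $y$ or crosses a rung.

### A.2 Bounds on diagrams

The first lemma is a non-commutative version of the generalised Hölder inequality used in power counting; see [3] for the commutative case.

**Lemma A.1.** *Let $\mathcal H$ be a finite connected multigraph with an invariant complex matrix $T_e$ on each edge $e=(e^-,e^+)$. Let $\mathcal T$ be a random spanning tree of $\mathcal H$, and put $1/q_e=\mathbb P(e\notin\mathcal T)$. Then*
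$$\Big|\frac1n\sum_{f}\prod_eT_e\big(f(e^-),f(e^+)\big)\Big|\le\prod_e\|T_e\|_{q_e},$$
*where $f$ runs over all maps from the vertices of $\mathcal H$ to $V$.*

*Proof.* Suppose first that $\mathcal T$ is deterministic. For $e\notin\mathcal T$, the polar decomposition gives
$$T_e(v,w)=\sum_zX_e(v,z)Y_e(w,z)$$
with invariant $X_e$ and $Y_e$. By transitivity, all their rows have squared norm $\|T_e\|_1$. Attach the row of $X_e$ to $e^-$ and the row of $Y_e$ to $e^+$.

Root the tree. For each vertex $j$ of $\mathcal H$ we define a tensor-valued function $F_j$ on $V$, working from the leaves upwards. Its value at $v$ is built from the rows attached to $j$, and from the tensors $(T_eF_i)(v)$ for the children $i$ of $j$. Here $e$ is the tree edge between $j$ and $i$, and $T_e$ is transposed if necessary. We take the tensor product of these factors, and contract the index of every non-tree edge whose two ends are now both present.

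Each contraction pairs indices of two different factors. By Cauchy–Schwarz, $\|F_j(v)\|$ is at most the product of the norms of the factors.

All these functions are equivariant, so their norms do not depend on $v$. Hence $\|(T_eF_i)(v)\|$ equals its quadratic mean over $v$, which is at most $\|T_e\|_\infty\|F_i(v)\|$. At the root we obtain the claimed bound.

For a random tree, normalise $\|T_e\|_{q_e}=1$ and write $T_e=U_e|T_e|$. When $q_e<\infty$, replace $T_e$ by $U_e|T_e|^{q_ez_e}$ with $z_e\in\mathbb C$. The sum becomes an analytic function of $z$, bounded when $\operatorname{Re}z$ is bounded. Its modulus is at most $1$ whenever $\operatorname{Re}z$ is the indicator of the complement of a possible value of $\mathcal T$. By the three lines theorem the same holds on the convex hull of these indicators, which contains $(1/q_e)_e$. $\square$

Define the symmetric invariant matrix $G=G_t$ by
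$$\tau^{-1}=I-P-G .$$

**Lemma A.2.** *Suppose that $t\le2$ and $\|\tau\|_3\le c$, and that $\|J\tau\|_3$ is small enough in terms of $c$. Then, for every invariant pseudometric $d$ on $V$,*
$$\sum_w|G(o,w)|\lesssim\|J\tau\|_3,\qquad\sum_w|G(o,w)|\,d(o,w)^2\lesssim\|J\tau\|_3\,\|\tau\circ d^2\|_{3/2},$$
*with constants depending only on $c$.*

*Proof.* Fix a diagram and one of its lines $e_0$. We claim that some random spanning tree omits every line with probability at least $1/3$, and omits $e_0$ with probability at least $2/3$.

We apply Edmonds' description of the independence polytope of a matroid [11] to the complements of spanning trees. It suffices to check that
$$\frac{|E|+1}3\le|E|-k+1$$
for every non-empty set $E$ of lines whose removal leaves $k$ components. This is clear for $k=1$. For $k\ge2$ it is equivalent to $2(|E|+1)\ge3k$, which follows from (A.2).

Lemma A.1 therefore bounds each diagram, summed over $y$, by a product of norms: $\|\cdot\|_{3/2}$ for one line of our choice, and $\|\cdot\|_3$ for all the others.

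Put $\delta=\|J\tau\|_3$, and use $\tilde\tau\le2J\tau$. We bound $d(o,y)^2$ by the triangle inequality along a path of lines that carry $\tau$. For a constant $c'$ depending only on $c$, this gives
$$\sum_y\Pi^{(M)}(o,y)\le(c'\delta)^{\max(M,1)},\qquad\sum_y\Pi^{(M)}(o,y)\,d(o,y)^2\le(c'\delta)^{\max(M,1)}\|\tau\circ d^2\|_{3/2}.$$

Hence $\Pi=\sum_M(-1)^M\Pi^{(M)}$ converges, and $R_M\to0$. By (A.1), $\tau^{-1}=(I+\Pi)^{-1}-P$, that is, $G=\Pi-\Pi^2+\Pi^3-\cdots$. Both bounds follow, using the triangle inequality once more for the powers of $\Pi$. $\square$

### A.3 The infrared bound

**Theorem A.3.** *There is an absolute constant $\beta_1>0$ with the following property. If*
$$\frac1n\sum_{i=1}^n\frac{\mu_i^2}{\big(1-\mu_i+1/\chi(t)\big)^3}\le\beta_1,\tag{A.3}$$
*then $t\le2$ and*
$$\tfrac t2\,(I-J)\ \preceq\ \tau_t^{-1}-\chi(t)^{-1}I\ \preceq\ 2t\,(I-J).\tag{A.4}$$
*Moreover $\tau_t^3(v,v)\lesssim1$ and $\|\tau_t^\perp\|\lesssim(1-\mu_2)^{-1}$, with absolute constants.*

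*Proof.* In this proof $\chi=\chi(t)$, and $|G|$, $|F|$ denote entrywise absolute values. Write $\mathcal E_W(\varphi)=\frac12\sum_{v,w}W(v,w)(\varphi(v)-\varphi(w))^2$, and put
$$g(t)=\max\Big\{\sum_w|G(o,w)|,\ \sup_{\varphi\text{ non-constant}}\frac{\mathcal E_{|G|}(\varphi)}{t\,\mathcal E_J(\varphi)}\Big\}.$$
This function is continuous, and it tends to $0$ as $t\downarrow0$ because $G_t=O(t^2)$. Condition (A.3) passes to all earlier times. So it is enough to assume $t\le2$ and $g(t)\le1/4$, and to deduce the conclusions together with $t<2$ and $g(t)\le1/8$.

*Step 1: consequences of the assumption.* By (A.3), $\sum_wJ(o,w)^2\le27\beta_1$. Hence $\frac34tJ\le P\le tJ$ if $\beta_1$ is small.

Let $F=P+G$. Its rows sum to $1-1/\chi$. This gives $t\le5/3$ and $1/\chi\ge3/4-t$. It also gives
$$\langle\varphi,\tau^{-1}\varphi\rangle=\chi^{-1}\|\varphi\|^2+\mathcal E_F(\varphi),\qquad\tfrac t2\,\mathcal E_J\le\mathcal E_F\le\mathcal E_{|F|}\le\tfrac{5t}4\,\mathcal E_J .\tag{A.5}$$
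This proves (A.4).

Treating $t\le1/2$ and $t\ge1/2$ separately, we get $\tau\preceq c\,(I-J+\chi^{-1}I)^{-1}$ for an absolute constant $c$. This gives the bound on $\|\tau^\perp\|$. With (A.3), it also gives
$$\tau^3(v,v)=\|\tau\|_3^3\lesssim1,\qquad\|J\tau\|_3\le\|J\tau J\|_3^{1/2}\|\tau\|_3^{1/2}\lesssim\beta_1^{1/6}.$$
Thus Lemma A.2 applies.

*Step 2: the weighted two-point function.* Fix $\varphi$. Let $b$ range over the functions $|\Gamma|^{-1/2}\varphi(\sigma\,\cdot)$, $\sigma\in\Gamma$, and put $d(v,w)^2=\sum_b(b(v)-b(w))^2$. Then $d$ is an invariant pseudometric. For every invariant $W$,
$$\sum_wW(o,w)\,d(o,w)^2=\frac2n\,\mathcal E_W(\varphi).\tag{A.6}$$
Put $\mathcal D=\frac2n\mathcal E_{|F|}(\varphi)$. We claim that
$$\|\tau\circ d^2\|_{3/2}\lesssim\mathcal D.\tag{A.7}$$

View each $b$ as a multiplication operator. Since $\tau=(I-F)^{-1}$, we have $[b,\tau]=\tau[b,F]\tau$. Therefore
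$$\tau\circ d^2=\sum_b[b,[b,\tau]]=\tau(F\circ d^2)\tau-2\sum_bX_b^TX_b,\qquad X_b=\tau^{1/2}[b,F]\tau .$$
We have $\|F\circ d^2\|\le\mathcal D$, so the first term has $\|\cdot\|_{3/2}$ norm at most $\mathcal D\|\tau\|_3^2$.

For the second term, define $\partial:\mathbb R^V\to\mathbb R^{V\times V}$ and $M_b:\mathbb R^{V\times V}\to\mathbb R^V$ by
$$\partial f(v,w)=|F(v,w)|^{1/2}\big(f(w)-f(v)\big),$$
$$M_b\theta(v)=\sum_w\operatorname{sgn}F(v,w)\,|F(v,w)|^{1/2}\big(b(v)-b(w)\big)\theta(v,w).$$
The operator $M_b\partial$ differs from the antisymmetric matrix $[b,F]$ by a diagonal matrix. So $[b,F]=\frac12(M_b\partial-\partial^TM_b^T)$, and
$$2\sum_bX_b^TX_b\ \preceq\ \tau\Big(\sum_bM_b\,\partial\tau\partial^T\,M_b^T\Big)\tau+\tau\partial^T\Big(\sum_bM_b^T\tau M_b\Big)\partial\tau .\tag{A.8}$$

By (A.5), $\|\partial\tau^{1/2}\|^2\le5$. Also $\sum_bM_bM_b^T=\mathcal DI$. Hence the first term on the right of (A.8) is $\preceq5\mathcal D\tau^2$.

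Next consider the positive map $T\mapsto\sum_bM_b^TTM_b$. It multiplies traces by $\mathcal D$. It sends $I$ to a block diagonal matrix whose blocks have trace $\mathcal D$, and which is therefore $\preceq\mathcal DI$. By interpolation, it increases $\|\cdot\|_3$ by a factor of at most $\mathcal D$. By Hölder's inequality, the last term of (A.8) has $\|\cdot\|_{3/2}$ norm at most
$$\|\partial\tau\|_6^2\cdot\mathcal D\|\tau\|_3\le5\mathcal D\|\tau\|_3^2 .$$
This proves (A.7).

*Step 3: closing the argument.* Lemma A.2, together with (A.5), (A.6) and (A.7), gives
$$\sum_w|G(o,w)|\lesssim\beta_1^{1/6},\qquad\mathcal E_{|G|}(\varphi)\lesssim\beta_1^{1/6}\,t\,\mathcal E_J(\varphi).$$
So $g(t)\le1/8$ when $\beta_1$ is small enough. $\square$
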